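# Bochner–Riesz means on flat and polyhedral cones: transference from Euclidean space without loss

Claude

*Autonomous unpublished manuscript*

**Abstract.** Jia, Zhang and Zheng proved that Bochner–Riesz means on a two-dimensional flat cone are $L^p$-bounded above the critical index. We show that the whole functional calculus of such a cone factors through that of the plane, by operators bounded on every $L^p$ with $1<p<\infty$. We prove the same for every three-dimensional polyhedral cone, and for products. These spaces therefore have exactly the Euclidean $L^p\to L^q$ spectral multipliers for $1<p,q<\infty$. In dimension two we obtain the weak-type endpoint estimate for all $p<4/3$ and the sharp maximal theorem for $2\le p<\infty$. In dimension three, the Bochner–Riesz conjecture on any polyhedral cone is equivalent to the conjecture on $\mathbb R^3$.

## 1. Introduction

For a nonnegative Laplacian $\Delta_X$ on a space of dimension $d$, write
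$$P_X=\sqrt{\Delta_X},\qquad S_R^\delta=(1-\Delta_X/R^2)_+^\delta,\qquad \delta_c(p,d)=\max\{0,\ d|\tfrac12-\tfrac1p|-\tfrac12\}.$$
Let $S^1_\sigma=\mathbb R/2\pi\sigma\mathbb Z$, and let $X_\sigma$ be the flat cone over this circle. On a cone, the $L^p$ norm of $S_R^\delta$ does not depend on $R$.

### Known results

Jia, Zhang and Zheng [JZZ] proved that $S_R^\delta$ is bounded on $L^p(X_\sigma)$, and on planar sectors, when $\delta>\delta_c(p,2)$. This extends the Carleson–Sjölin theorem [CS].

The abstract theories in [COSY] and [CLSY] deduce endpoint and maximal bounds from estimates of Stein–Tomas type. On $X_\sigma$, where the required input comes from [Fo, BFM], they reach at most the range $\max(p,p')\ge6$. I know of no sharp Bochner–Riesz result for general three-dimensional polyhedral cones.

For scaling-critical potentials on Euclidean space, $L^p$-bounded intertwining operators were constructed in [MSZ], [FSWZZ] and [DGZ]. I take from these papers the idea of treating a product of Hankel transforms as a Mellin multiplier. Their $L^p$ bounds rest on a one-to-one pairing of angular modes whose Bessel orders differ by a bounded amount. No such pairing exists between $X_\sigma$ and $\mathbb R^2$ when $\sigma\ne1$, because the orders $|k|/\sigma$ and $|k|$ have different densities.

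### New results

A *link* is either a circle $S^1_\sigma$ or a closed surface of curvature $1$ with finitely many conical points of arbitrary angles. A conical point is modelled on the pole $\varphi=0$ of the *spindle*
$$\Sigma_\sigma=\big([0,\pi]\times S^1_\sigma,\ d\varphi^2+\sin^2\varphi\,d\theta^2\big),\qquad \Sigma_1=S^2 .$$
The cone $C(Y)$ over a link $Y$ has metric $dr^2+r^2g_Y$. On links and their cones we use the Friedrichs extension of the Laplacian from the regular part.

Let $\mathcal C$ be the class of finite products of the following spaces:

- Euclidean spaces;
- cones $C(Y)$ over links;
- planar sectors, and cones in $\mathbb R^3$ over spherical polygons (not necessarily convex), with the Dirichlet or the Neumann condition.

Write $X\prec X'$ if there are finitely many operators $W_j:L^2(X)\to L^2(X')$, bounded on $L^p$ for all $1<p<\infty$, such that
$$\sum_jW_j^*W_j=I,\qquad W_j\,m(P_X)=m(P_{X'})\,W_j$$
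for every bounded Borel function $m$. In that case
$$m(P_X)=\sum_jW_j^*\,m(P_{X'})\,W_j. \tag{1.1}$$

**Theorem A.** *If $X\in\mathcal C$ has dimension $d$, then $X\prec\mathbb R^d$ and $\mathbb R^d\prec X$. Consequently, for $1<p,q<\infty$ and $1\le a,b\le\infty$,*
$$\|m(P_X)\|_{L^{p,a}(X)\to L^{q,b}(X)}\approx\|m(|D|)\|_{L^{p,a}(\mathbb R^d)\to L^{q,b}(\mathbb R^d)}, \tag{1.2}$$
*with constants independent of the bounded Borel function $m$.*

**Theorem B.** *Let $X\in\mathcal C$ have dimension $d\ge2$.*

*(a) For $1\le p\le\infty$ and $\delta\ge0$, the means $S_R^\delta$ are bounded on $L^p(X)$ if and only if they are bounded on $L^p(\mathbb R^d)$. For $1<p<\infty$ the same is true of weak type $(p,p)$. Moreover, $S_R^{(d-1)/2}$ is of weak type $(1,1)$ on $X$.*

*(b) If $d=2$ and $1\le p<4/3$, then at the critical index*
$$\|S_R^{\delta_c(p,2)}f\|_{L^{p,\infty}(X)}\lesssim\|f\|_{L^p(X)}.$$

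*(c) If $d=2$, $2\le p<\infty$ and $\delta>\delta_c(p,2)$, then*
$$\big\|\sup_{R>0}|S_R^\delta f|\big\|_{L^p(X)}\lesssim\|f\|_{L^p(X)},$$
*and $S_R^\delta f\to f$ almost everywhere as $R\to\infty$.*

*(d) For $1<p<\infty$ and $s\ge0$, the local smoothing estimate*
$$\|e^{itP_X}(1+P_X)^{-s}f\|_{L^p([1,2]\times X)}\lesssim\|f\|_{L^p(X)}$$
*holds if and only if it holds on $\mathbb R^d$. By [GWZ], it therefore holds for $d=2$, $p\ge4$ and $s>\frac12-\frac2p$.*

For $d=2$, part (a) and [CS] recover the theorem of [JZZ]. For $d=3$, part (a) and [Wu] give boundedness for $\delta>\delta_c(p,3)$ and $\max(p,p')\ge13/4$ on every polyhedral cone. A proof of the full conjecture on $\mathbb R^3$ has been announced in [OAI]. Granting it, $\delta>\delta_c(p,3)$ is necessary and sufficient on all these cones for every $p\neq2$. None of our proofs uses [OAI].

We do not treat compact polygons, or cones of dimension at least four outside $\mathcal C$.

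**Method.** Instead of pairing modes, we place a partition of unity on the link between two Hankel transforms. The resulting operators are $L^p$-bounded provided the cutoffs satisfy an $L^p$ version of Egorov's theorem slightly beyond time $\pi/2$ (§3). On circles this follows from M. Riesz's theorem (§4). On spherical surfaces it must hold in spite of diffraction. We deduce it from the two-dimensional case by a conformal map (§5) and a Dyson series (§6).

## 2. Preliminaries

Let $Y$ be a link and $n=\dim Y+1$. Put $\nu=(\Delta_Y+(n-2)^2/4)^{1/2}$, and let $\Pi_\lambda$ be the eigenprojections of $\nu$. Primes refer to a second link $Y'$ of the same dimension. We use three standard facts.

**(F1)** The metric of $Y$ is uniformly comparable to a smooth one, so its heat kernel has Gaussian upper bounds [SC]. Hence the eigenvalue counting function and $\|\Pi_\lambda\|_{1\to\infty}$ grow polynomially, and eigenfunctions span a dense subspace of $L^p$ for $p<\infty$. By [DOS], for $1<p<\infty$,
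$$\|b(\nu)\|_{p\to p}\lesssim\max_{j\le2}\ \sup_{\lambda\ge0}|\lambda^jb^{(j)}(\lambda)|.$$

**(F2)** Waves propagate at unit speed. So if $F$ is even and $\operatorname{supp}\hat F\subset[-a,a]$, then $F(\nu)f$ is supported in the $a$-neighbourhood of $\operatorname{supp}f$ and depends only on the metric there. The same holds for $F(P_X)$.

**(F3)** The Hankel transform
$$H_\lambda f(\rho)=\int_0^\infty(r\rho)^{1-n/2}J_\lambda(r\rho)f(r)\,r^{n-1}dr$$
is a unitary involution. So is $H=\sum_\lambda H_\lambda\otimes\Pi_\lambda$ on $L^2(C(Y))$, and $m(P_{C(Y)})=H\,m(\rho)\,H$; see [CT].

For a bounded operator $T:L^2(Y)\to L^2(Y')$, define
$$W_T=H'(I\otimes T)H .$$
By (F3), $W_T$ intertwines the functional calculi of the two cones, and
$$\sum_jT_j^*T_j=I\quad\Longrightarrow\quad\sum_jW_{T_j}^*W_{T_j}=I. \tag{2.1}$$

We also need a known joint multiplier theorem; compare [Wr, XYZ].

**Lemma 2.1.** *If $|\partial_\lambda^j\partial_\tau^kb(\lambda,\tau)|\le\langle\lambda\rangle^{-j}\langle\tau\rangle^{-k}$ on $\mathbb R^2$ for $j,k\le10$, then $b(\nu,D_x)$ has norm at most $C_p$ on $L^p(\mathbb R\times Y)$, for $1<p<\infty$.*

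*Proof.* Decompose $b$ dyadically in each variable and expand each piece in a Fourier series. This gives
$$b=\sum_{l\in\mathbb Z^2}\sum_{j,k\ge0}c^l_{jk}\,\phi_j^{l_1}(\lambda)\phi_k^{l_2}(\tau),\qquad|c^l_{jk}|\lesssim\langle l\rangle^{-10},$$
where $\phi_j^{l_1}(u)=\phi_j(u)e^{icl_12^{-j}u}$ and the $\phi_j$ are dyadic bumps.

For any signs, $\sum_j\pm\phi_j^{l_1}(\nu)$ and $\sum_k\pm\phi_k^{l_2}(D_x)$ have norm $O(\langle l\rangle^2)$, by (F1) and Mikhlin's theorem. Khintchine's inequality for double sums then gives
$$\Big\|\Big(\sum_{j,k}|\phi_j^{l_1}(\nu)\phi_k^{l_2}(D_x)f|^2\Big)^{1/2}\Big\|_p\lesssim\langle l\rangle^4\|f\|_p .$$
Pair this with the analogous square function in $L^{p'}$, formed with wider, unmodulated bumps. The $l$-th term then has norm $O(\langle l\rangle^{-6})$, which is summable. ∎

## 3. From the link to the cone

For $T$ as above, put
$$T(s)=e^{is\nu'}Te^{-is\nu},\qquad T_{\lambda'\lambda}=\Pi'_{\lambda'}T\Pi_\lambda,\qquad\operatorname{ad}T=\nu'T-T\nu .$$
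Thus $\operatorname{ad}^kT$ has blocks $(\lambda'-\lambda)^kT_{\lambda'\lambda}$.

Call $T$ *tame* if $\sup_{|s|\le2}\|T(s)\|_{p\to p}<\infty$ for all $1<p<\infty$. Sums, products and adjoints of tame operators are tame.

Call $T$ *admissible* if $\operatorname{ad}^kT$ is tame for every $k\ge0$. In that case $\partial_s^kT(s)=i^k(\operatorname{ad}^kT)(s)$.

**Proposition 3.1.** *If $T$ is admissible, then $W_T:L^p(C(Y))\to L^p(C(Y'))$ is bounded for $1<p<\infty$.*

*Proof.* Write $a=\lambda'-\lambda$. Since $\operatorname{ad}^NT$ is bounded on $L^2$, (F1) gives
$$\|T_{\lambda'\lambda}\|_{p\to p}\le C_N\langle\lambda\rangle^C\langle\lambda'\rangle^C\langle a\rangle^{-N}\quad\text{for all }N. \tag{3.1}$$
It suffices to apply $W_T$ to finite sums of products of a function in $C_c^\infty(0,\infty)$ and an eigenfunction. For such inputs, (3.1) justifies the rearrangements below.

*Step 1: the Mellin symbol.* Let $\mathcal Mf(w)=\int_0^\infty f(r)r^{n/2+w}\,dr/r$. The formula
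$$\int_0^\infty J_\lambda(u)u^w\,du=2^w\,\frac{\Gamma(\frac{\lambda+1+w}2)}{\Gamma(\frac{\lambda+1-w}2)}$$
shows that, on $\operatorname{Re}w=0$, the operator $H_{\lambda'}H_\lambda$ multiplies $\mathcal Mf(w)$ by
$$\frac{\Gamma(\frac{\lambda'+1+w}2)\,\Gamma(\frac{\lambda+1-w}2)}{\Gamma(\frac{\lambda'+1-w}2)\,\Gamma(\frac{\lambda+1+w}2)} .$$
Since $\lambda,\lambda'\ge n/2-1$, this function is holomorphic in $|\operatorname{Re}w|<n/2$. It is bounded on closed substrips by Stirling's formula. We may therefore move the inversion contour to $\operatorname{Re}w=\gamma:=n/p-n/2$.

The map $f\mapsto e^{-nx/p}f(e^{-x},\cdot)$ is an isometry of $L^p(C(Y))$ onto $L^p(\mathbb R\times Y)$. It turns $W_T$ into
$$\sum_{\lambda',\lambda}G(\lambda',\lambda,D_x)\otimes T_{\lambda'\lambda},\qquad G(\lambda',\lambda,\tau)=\exp\int_\lambda^{\lambda'}\Phi(u,\tau)\,du, \tag{3.2}$$
where, with $\psi=\Gamma'/\Gamma$,
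$$\Phi(u,\tau)=\tfrac12\psi\big(\tfrac{u+1+\gamma+i\tau}2\big)-\tfrac12\psi\big(\tfrac{u+1-\gamma-i\tau}2\big).$$
In a half-plane $\operatorname{Re}z\ge c>0$ we have $\psi(z)=\log z+O(|z|^{-1})$ and $\psi^{(j)}(z)=O(|z|^{-j})$ for $j\ge1$. So for $u\ge n/2-1$ and $j+k\ge1$,
$$\Phi=i\arctan\frac{\tau}{u+1}+O\Big(\frac1{1+u}\Big),\qquad|\partial_u^j\partial_\tau^k\Phi|\lesssim(1+u+|\tau|)^{-j-k}. \tag{3.3}$$
It follows that $|G|+\langle\tau\rangle|\partial_\tau G|\lesssim\langle a\rangle^C$. By Mikhlin's theorem, $\|G(\lambda',\lambda,D_x)\|_{p\to p}\lesssim\langle a\rangle^C$.

*Step 2: reduction to nearby eigenvalues.* Since $\pi/2<1.6$, we can fix $L\ge2$ with $|\Phi|\le1.6$ for $u\ge L/2$. Choose a symbol $\zeta(\lambda,a)$ of order zero that is supported in $\{\lambda\ge L,\ |a|\le\lambda/2\}$ and equals $1$ on $\{\lambda\ge2L,\ |a|\le\lambda/4\}$.

Where $\zeta\ne1$ we have $\langle\lambda\rangle+\langle\lambda'\rangle\lesssim\langle a\rangle$. By (3.1) and (F1), the sum (3.2) with the factor $1-\zeta$ inserted converges absolutely in operator norm. By Fourier inversion, the remaining part is
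$$\int_{\mathbb R}T(s)\,g(s,\nu,D_x)\,ds,\qquad g(s,\lambda,\tau)=\frac1{2\pi}\int\zeta(\lambda,a)\,G(\lambda+a,\lambda,\tau)\,e^{-isa}\,da. \tag{3.4}$$
Fix $\beta\in C_c^\infty(-2,2)$ equal to $1$ on $[-1.8,1.8]$, and split the $s$-integral using $\beta$ and $1-\beta$.

*Step 3: large times.* For $|s|\ge1.8$, on the support of $\zeta$,
$$\partial_a(Ge^{-isa})=(\Phi(\lambda+a,\tau)-is)\,Ge^{-isa},\qquad|\Phi-is|\ge|s|/9 .$$
Integrate by parts in $a$ using this identity. Each derivative falls on $\zeta$ or on $\Phi$, so by (3.3) each step gains a factor $(\lambda|s|)^{-1}$. Thus
$$|g|+\langle\tau\rangle|\partial_\tau g|\le C_N\lambda^{C-N}|s|^{-N}.$$
By (3.1), $\|T(s)\Pi_\lambda\|_{p\to p}\lesssim\langle\lambda\rangle^C$ for all real $s$. Mikhlin's theorem now shows that
$$\sum_\lambda\int(1-\beta(s))\,g(s,\lambda,D_x)\otimes T(s)\Pi_\lambda\,ds$$
converges absolutely in operator norm.

*Step 4: small times.* By (3.3),
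$$|\partial_\lambda^j\partial_\tau^k[\zeta(\lambda,a)G(\lambda+a,\lambda,\tau)]|\lesssim\langle a\rangle^{C+j+k}\langle\lambda\rangle^{-j}\langle\tau\rangle^{-k}.$$
Define $b(s,\lambda,\tau)$ as $g$ was defined, with an extra factor $(1+a^2)^{-N}$ in the integral. For large $N$, Lemma 2.1 bounds $b(s,\nu,D_x)$ on $L^p$ uniformly in $s$.

Since $g=(1-\partial_s^2)^Nb$, the rest of (3.4) equals
$$\int_{-2}^2\Big((1-\partial_s^2)^N[\beta(s)T(s)]\Big)\,b(s,\nu,D_x)\,ds .$$
This is bounded on $L^p$ because $T$ is admissible. ∎

## 4. Two-dimensional cones

Let $\kappa\in C_c^\infty(\mathbb R)$ be supported in an interval shorter than both $S^1_\sigma$ and $S^1_{\sigma'}$. For $f$ on $S^1_\sigma$, let $T_\kappa f$ be $\kappa f$, regarded as a function on $S^1_{\sigma'}$.

**Lemma 4.1.** *$T_\kappa$ is admissible.*

*Proof.* The eigenfunctions on $S^1_\sigma$ are $e^{i\mu\theta}$ with $\mu\in\sigma^{-1}\mathbb Z$, and $\nu=|D_\theta|$. Let $E_+$ project onto $\mu\ge0$, and put $E_-=I-E_+$. By M. Riesz's theorem, $E_\pm$ are bounded on $L^p$. Hence $e^{is\nu}=\sum_\pm e^{\pm isD_\theta}E_\pm$ is uniformly bounded on $L^p$. It remains only to bound $\operatorname{ad}^kT_\kappa$.

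The matrix of $T_\kappa$ is $c\,\hat\kappa(\mu'-\mu)$. Therefore
$$\operatorname{ad}^kT_\kappa=\sum_\pm E'_\pm\,T_{(\pm D)^k\kappa}\,E_\pm+\sum_\pm E'_\mp(\operatorname{ad}^kT_\kappa)E_\pm .$$
The first sum is bounded on $L^p$. In the second, $|\mu'-\mu|=|\mu'|+|\mu|$, so its matrix decreases rapidly and its kernel is smooth. ∎

Take a fine partition of unity $\sum\kappa_j^2=1$ on $S^1_\sigma$. Then (2.1) and Proposition 3.1 give
$$X_\sigma\prec X_{\sigma'}\qquad\text{for all }\sigma,\sigma'>0. \tag{4.1}$$

For dimension three we need to express waves on $X_\sigma$, away from the tip, in terms of free waves. Let $I$ be an interval of length less than $\min(1,\sigma)$. For $0<r_0<r_1$, regard $U=\{r_0<r<r_1,\ \theta\in I\}$ as a subset of both $X_\sigma$ and $\mathbb R^2$. Write $P=P_{X_\sigma}$.

**Lemma 4.2.** *There are operators $V_\pm:L^p(X_\sigma)\to L^p(\mathbb R^2)$, bounded for all $1<p<\infty$, and symbols $q_\pm(x,\xi)$ of order zero vanishing for $|\xi|\le1$, with the following property. For $f\in C_c^\infty((0,\infty)\times S^1_\sigma)$ and $(t,x)\in\mathbb R\times U$,*
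$$e^{-itP}f(x)=\sum_\pm\int_{\mathbb R^2}e^{i(x\cdot\xi-t|\xi|)}q_\pm(x,\xi)\,\widehat{V_\pm f}(\xi)\,d\xi+\mathcal Rf(t,x),$$
*where $\mathcal Rf$ and each of its derivatives is $O(\|f\|_1)$.*

*Proof.* For $\mu\ge0$ and $z>0$, Schläfli's formula [Wa, §6.2] reads
$$J_\mu(z)=\frac1{2\pi}\int e^{i(z\sin\alpha-\mu\alpha)}\,d\alpha,$$
along the polygonal path through $-\pi-i\infty,\ -\pi,\ \pi,\ \pi-i\infty$.

Take $\eta\in C_c^\infty(-\frac{3\pi}4,\frac{3\pi}4)$ equal to $1$ on $[-\frac{2\pi}3,\frac{2\pi}3]$, and extend it by zero along the path. Where $\eta\ne1$, $\cos\alpha$ is real and at most $-\frac12$. There the derivative of the phase has modulus $z|\cos\alpha|+\mu$.

Integrate by parts on this portion. The corners contribute nothing, because the integrand is holomorphic near them. For $z\ge r_0$ we obtain
$$J_\mu(z)=\frac1{2\pi}\int_{\mathbb R}\eta(\alpha)e^{i(z\sin\alpha-\mu\alpha)}d\alpha+O_N\big((z+\mu)^{-N}\big), \tag{4.2}$$
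with the same bound for every $z$-derivative of the error.

Write $g=Hf=\sum_\mu g_\mu(\rho)e^{i\mu\theta}$. Since $|J_{|\mu|}|\le1$, we have $|g_\mu|\lesssim\|f\|_1$. Also
$$e^{-itP}f=\sum_\mu e^{i\mu\theta}\int_0^\infty e^{-it\rho}J_{|\mu|}(r\rho)g_\mu(\rho)\,\rho\,d\rho .$$
Split this integral using the cutoff $\beta(\rho)$ of §3. The part with $\beta(\rho)$ belongs to $\mathcal Rf$, by the power series of $J_{|\mu|}$. In the other part insert (4.2), whose error also belongs to $\mathcal Rf$. What remains is
$$\frac1{2\pi}\sum_\pm\iint(1-\beta(\rho))\,\eta(\alpha)\,e^{i\rho(r\sin\alpha-t)}\,(E_\pm g)(\rho,\theta\mp\alpha)\,\rho\,d\rho\,d\alpha .$$

Substitute $\omega=\theta\mp(\alpha-\frac\pi2)$ and $\xi=\rho(\cos\omega,\sin\omega)$. Then $r\rho\sin\alpha=x\cdot\xi$. For $\theta\in I$, the variable $\omega$ stays in an interval of length at most $\frac{3\pi}2+1<2\pi$. Choose a smooth $\kappa_\pm$ equal to $1$ there and supported in an interval of length less than $2\pi$. The stated formula follows with
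$$q_\pm=\tfrac1{2\pi}(1-\beta(\rho))\,\eta\big(\tfrac\pi2\pm(\theta-\omega)\big),\qquad\widehat{V_\pm f}(\xi)=\kappa_\pm(\omega)\,(E_\pm g)(\rho,\omega\mp\tfrac\pi2).$$

The unitary Fourier transform on $\mathbb R^2=X_1$ is $e^{-i\pi\nu'/2}H'$. Hence $V_\pm=W_T$ with
$$T=e^{i\pi\nu'/2}\,T_{\kappa_\pm}\,e^{-i\pi\nu/2}E_\pm,$$
where $\kappa_\pm$ is split into finitely many short pieces if necessary. The outer factors are $L^p$-bounded and commute with $\nu'$ and $\nu$ respectively. So $T$ is admissible by Lemma 4.1, and Proposition 3.1 applies. ∎

## 5. An Egorov theorem on the spindle

In this section and the next, links are two-dimensional.

An operator $K$ is *smoothing* if $\nu'^kK\nu^k$ is bounded on $L^2$ for all $k$. By (F1), smoothing operators are admissible.

An *elementary operator* from $Y$ to $Y'$ is obtained as follows. Take discs $O\subset Y$ and $O'\subset Y'$ in the regular parts, both identified isometrically with one disc in $S^2$. Then take a pseudodifferential operator of order zero whose kernel is compactly supported in $O'\times O$.

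Let $\Psi(Y,Y')$ consist of the finite sums of elementary and smoothing operators. By pseudolocality, the discs in such a sum may be taken as small as we wish.

By interior elliptic regularity, elementary operators preserve the domains of all powers of the Laplacian. So does multiplication by a smooth function that is constant near each conical point. Composing either kind of operator with a smoothing operator therefore gives a smoothing operator.

Given $0<\epsilon<0.1$, choose an even Schwartz function $\phi$ with $\int\phi=1$ and $\operatorname{supp}\hat\phi\subset[-\epsilon,\epsilon]$. Put $\Theta(\lambda)=\int_{-\lambda}^\lambda\phi$. This function is odd, its Fourier transform is supported in $[-\epsilon,\epsilon]$, and $\Theta-1$ decreases rapidly at $+\infty$. Modulo smoothing operators, uniformly in $s$,
$$\nu\equiv\nu\,\Theta(\nu),\qquad e^{-is\nu}\equiv\cos(s\nu)-i\,\Theta(\nu)\sin(s\nu). \tag{5.1}$$
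Fact (F2) applies to the two right sides, with $a=\epsilon$ and $a=|s|+\epsilon$ respectively.

We use Penrose's conformal map. For $|s|+\varphi<\pi$, put
$$\Omega=\cos s+\cos\varphi,\qquad t=\frac{\sin s}\Omega,\qquad r=\frac{\sin\varphi}\Omega .$$
For $f$ on $\Sigma_\sigma$, define $\tilde f$ on $X_\sigma$ by $\tilde f(\tan\frac\varphi2,\theta)=(1+\cos\varphi)^{1/2}f(\varphi,\theta)$. The next lemma checks that this map preserves positive frequency.

**Lemma 5.1.** *If $f$ is smooth and supported away from the poles, then*
$$(e^{-itP}\tilde f)(r,\theta)=\Omega^{1/2}\,(e^{-is\nu}f)(\varphi,\theta).$$

*Proof.* Fix $\mu\in\sigma^{-1}\mathbb Z$ and $b>0$. Put $\ell=|\mu|$ and $y=\frac{1-b}{1+b}\in(-1,1)$. By [Wa, §13.2],
$$u_b:=\int_0^\infty e^{-(b+it)\rho}\rho^\ell J_\ell(r\rho)\,d\rho=c_\ell\,r^\ell\big(r^2+(b+it)^2\big)^{-\ell-1/2}.$$
Using $r^2-t^2=(\cos s-\cos\varphi)/\Omega$, we find
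$$\Omega\,\big(r^2+(b+it)^2\big)=\tfrac12(1+b)^2e^{is}\big(1-2ye^{-is}\cos\varphi+y^2e^{-2is}\big).$$
The generating function of the Gegenbauer polynomials, with branches continued from $s=0$, now gives
$$u_b=c_{\ell,b}\,\Omega^{1/2}\sum_{k\ge0}y^ke^{-is(\ell+k+1/2)}\sin^\ell\!\varphi\;C_k^{\ell+1/2}(\cos\varphi).$$
The function $\sin^\ell\varphi\,C_k^{\ell+1/2}(\cos\varphi)e^{i\mu\theta}$ is an eigenfunction of $\nu$ with eigenvalue $\ell+k+\frac12$. Applying the last formula to $u_b-u_1$, we see that the identity of the lemma holds whenever
$$H\tilde f=\rho^{\ell-1}(e^{-b\rho}-e^{-\rho})e^{i\mu\theta}.$$

These functions span a dense subspace of $L^2(X_\sigma)$. To see this, differentiate an orthogonality relation in $b$ and use uniqueness of the Laplace transform. Since $\|f\|_2\le\sqrt2\|\tilde f\|_2$, both sides of the identity are continuous maps from $\tilde f\in L^2(X_\sigma)$ to $L^2_{\rm loc}$ of space-time. So the identity holds almost everywhere for all $\tilde f\in L^2$. For $f$ as in the statement, both sides are smooth off the axis, and it holds pointwise there. ∎

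**Proposition 5.2.** *An elementary operator $Q$ from $\Sigma_\sigma$ to $S^2$ is tame if its disc $O$ lies in $\{\varphi<\frac12\}$.*

*Proof.* For $\sigma=1$ this follows from the classical Egorov theorem on $S^2$. Otherwise $O$ avoids the pole. After subdividing and applying an isometry of $S^2$, we may assume that $O$ is relatively compact in $\{0<\varphi<\frac12,\ \theta\in I\}$, with $I$ as in Lemma 4.2. We may also assume that $O$ and $O'$ are identified by the coordinates $(\varphi,\theta)$.

Let $f$ on $\Sigma_\sigma$ and $f'$ on $S^2$ be smooth and supported away from the poles. Put $u=e^{-is\nu}f$ and $u'=e^{-is\nu'}f'$. We must show, uniformly for $|s|\le2$, that
$$|\langle Qu,u'\rangle|\lesssim\|f\|_p\|f'\|_{p'}. \tag{5.2}$$

*Smooth terms are harmless.* Suppose $w$ and all its derivatives are $O(\|f\|_1)$ on $O$. Then $Qw\in C_c^\infty(O')$, so $\|e^{is\nu'}Qw\|_\infty\lesssim\|f\|_1$. Hence $|\langle Qw,u'\rangle|\lesssim\|f\|_1\|f'\|_1$. The same argument with $Q^*$ handles smooth terms in $u'$.

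By (5.1) and (F2), data supported in $\{\varphi\ge2.8\}$ contribute only such terms. We may therefore assume that $f$ and $f'$ are supported in $\{\varphi\le3\}$. Then $\|\tilde f\|_1+\|\tilde f\|_p\lesssim\|f\|_p$, and likewise for $f'$ with exponent $p'$.

*The main terms.* For fixed $s$, the map $(\varphi,\theta)\mapsto x=(r,\theta)$ sends $O$ diffeomorphically into a set $U$ as in Lemma 4.2. One such $U$ works for all $|s|\le2$. A direct calculation gives $t\sin s+\cos s=(1+r^2\sin^2s)^{1/2}$. So the time slice becomes the graph
$$t=h_s(x)=\tan\frac s2+\frac{|x|^2\sin s}{1+\sqrt{1+|x|^2\sin^2s}},\qquad|\nabla h_s|<1 .$$

Apply Lemmas 5.1 and 4.2 to both $u$ and $u'$, and discard the smooth remainders. Then $\langle Qu,u'\rangle$ becomes a sum of four terms
$$\langle\tilde Q\,F_qV\tilde f,\ F_{q'}V'\tilde f'\rangle_{L^2(\mathbb R^2)},\qquad F_qv(x)=\int e^{i(x\cdot\xi-h_s(x)|\xi|)}q(x,\xi)\hat v(\xi)\,d\xi .$$
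Here $V$ and $V'$ are bounded on $L^p$ and $L^{p'}$. The operator $\tilde Q$ is a compactly supported pseudodifferential operator of order zero; it absorbs the Jacobian and the powers of $\Omega$. The symbols $q,q'$ have order zero, vanish for $|\xi|\le1$, and may be taken compactly supported in $x$.

Since $|\nabla h_s|<1$, the maps
$$x\mapsto x-h_s(x)\xi/|\xi|,\qquad\xi\mapsto\xi-|\xi|\nabla h_s(x)$$
are injective with nonzero Jacobian. Thus $F_q$ and $F_{q'}$ are Fourier integral operators of order zero associated with the same canonical graph. Integration by parts in $\xi$ shows that their kernels are smooth and rapidly decreasing outside a compact set.

By the composition theorem [Hö, §25.2–25.3], $F_{q'}^*\tilde QF_q$ is a compactly supported pseudodifferential operator of order zero plus an operator whose kernel is a Schwartz function. It is therefore bounded on $L^p(\mathbb R^2)$. All the data depend smoothly on $s\in[-2,2]$, so the bound is uniform. This proves (5.2). ∎

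## 6. General spherical links

Cover $Y$ by finitely many balls $B_j$, with distinct centres and radii less than $\frac14$, such that $2B_j$ is isometric to a cap about $\varphi=0$ in a spindle $Z_j=\Sigma_{\sigma_j}$. For a regular centre, $Z_j=S^2$.

Choose smooth $\chi_j\ge0$, compactly supported in $B_j$, with $\sum\chi_j^2=1$. A conical point lies in only one ball, so each $\chi_j$ is constant near each conical point. Let $A_jf$ be $\chi_jf$, regarded as a function on $Z_j$. Then $\sum A_j^*A_j=I$.

**Proposition 6.1.** *Each $A_j$ is admissible. So is every element of $\Psi(Y,Y')$, for any two-dimensional links $Y$ and $Y'$.*

*Proof.* *Step 1: commutators.* In computing $\operatorname{ad}$ modulo smoothing operators, (5.1) lets us replace $\nu$ by $\Lambda=\nu\Theta(\nu)$, with $\epsilon$ as small as we like. By (F2), $\Lambda$ moves supports by at most $\epsilon$. On functions supported well inside a regular disc, it agrees with $\Lambda_{S^2}$, a pseudodifferential operator of order one.

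If $Q$ is elementary, it follows that $\operatorname{ad}Q\equiv[\Lambda_{S^2},Q]$, which is elementary. Thus $\operatorname{ad}$ preserves $\Psi(Y,Y')$.

Similarly, $\operatorname{ad}A_i$ agrees modulo smoothing operators with the operator whose kernel is $\Lambda(x,y)(\chi_i(y)-\chi_i(x))$. This kernel is supported within distance $\epsilon$ of the diagonal and of $\operatorname{supp}d\chi_i$. The latter set is compact in the regular part of $B_i$. A partition of unity therefore shows that $\operatorname{ad}A_i\in\Psi(Y,Z_i)$, with arbitrarily small discs contained in $2B_i$.

*Step 2: the operators $K_{ij}=(\operatorname{ad}A_i)A_j^*$ are tame.* A sufficiently small disc meeting $\operatorname{supp}\chi_j$ lies in $2B_j$. So, modulo smoothing operators, $K_{ij}$ is a sum of elementary operators from $Z_j$ to $Z_i$ with both discs in $\{\varphi<\frac12\}$.

Each of these factors as $Q_2^*Q_1$, where $Q_1$ is elementary from $Z_j$ to $S^2$ and $Q_2$ is a cutoff from $Z_i$ to $S^2$. Both are tame by Proposition 5.2.

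*Step 3: the $A_j$ are tame.* Let $A=(A_j)$ be the column and $K=(K_{ij})$ the matrix of these operators. Since $A^*A=I$, we have $\operatorname{ad}A=KA$. Hence, strongly on $L^2$,
$$\frac d{ds}A(s)=iK(s)A(s).$$
For $0\le s\le2$, iteration gives the series
$$A(s)=\sum_{k\ge0}i^k\int_{0\le s_k\le\dots\le s_1\le s}K(s_1)\cdots K(s_k)\,A\,ds_1\cdots ds_k ,$$
which converges in the $L^2$ operator norm. By Step 2, the $k$-th term has $L^p$ operator norm $O(C_p^k/k!)$. Negative $s$ is treated in the same way. So each $A_j$ is tame.

*Step 4: conclusion.* Let $Q\in\Psi(Y,S^2)$, and write $Q=\sum_j(QA_j^*)A_j$. Each $QA_j^*$ is tame, as in Step 2, so $Q$ is tame. This holds for every two-dimensional link. Factoring elementary operators through $S^2$, we conclude that every element of $\Psi(Y,Y')$ is tame. Step 1 now gives both admissibility statements. ∎

## 7. Proof of Theorem A

The relation $\prec$ is transitive, by composition. It is also stable under products. Indeed, tensor products of $L^p$-bounded operators are $L^p$-bounded by Fubini's theorem. Tensor products of intertwiners intertwine the groups $e^{it\Delta}$, and hence the functional calculi. It therefore suffices to treat each kind of factor.

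**Cones over links.** Dimension two is (4.1). In dimension three, (2.1) and Propositions 3.1 and 6.1 give $L^p$-bounded intertwiners $W_{A_j}$ from $C(Y)$ to $C(Z_j)$, with $\sum W_{A_j}^*W_{A_j}=I$. The coordinates $(r\sin\varphi,\theta,r\cos\varphi)$ identify $C(Z_j)$ with $X_{\sigma_j}\times\mathbb R$. By (4.1), $X_{\sigma_j}\times\mathbb R\prec\mathbb R^3$. Composing, we get $C(Y)\prec\mathbb R^3$.

For the converse, take a fine partition of unity $\sum\kappa_j^2=1$ on $S^{n-1}$. Let $T_j$ multiply by $\kappa_j$ and copy the result isometrically into a fixed regular disc or arc of $Y$. These operators are admissible by Lemma 4.1 or Proposition 6.1, and $\sum T_j^*T_j=I$. Hence $\mathbb R^n\prec C(Y)$.

**Cones with boundary.** Let $D$ be an arc or a spherical polygon. Its double $Y$ is a link; let $\iota$ be the reflection, acting on functions. Let $E$ be $2^{-1/2}$ times odd extension in the Dirichlet case, and $2^{-1/2}$ times even extension in the Neumann case. Then $E$ is an $L^p$-bounded intertwiner with $E^*E=I$. So $C(D)\prec C(Y)\prec\mathbb R^n$.

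For the converse, choose the fixed disc or arc above inside $D$. Replace $T_j$ by $T_j'=2^{-1/2}(1\pm\iota)T_j$, with the sign matching the parity. These operators are admissible, and $\sum T_j'^*T_j'=I$ because $T_j^*\iota T_j=0$. The operators $W_{T_j'}$ take values in the range of $E$. Thus the operators $E^*W_{T_j'}$ give $\mathbb R^n\prec C(D)$.

Finally, by duality and real interpolation, all the $W_j$ and $W_j^*$ are bounded on $L^{p,a}$ for $1<p<\infty$. So (1.1), used in both directions, gives (1.2). ∎

## 8. Proof of Theorem B

**(a)** For $1<p<\infty$, apply (1.2). The case $p=\infty$ is dual to $p=1$.

For $p=1$ we use the following result of [COSY]. Suppose that balls have volume comparable to $r^d$, that waves have finite propagation speed, and that
$$\|F(P_X)\|_{1\to2}\lesssim R^{d/2}\|F(R\,\cdot)\|_{L^2}\quad\text{whenever }\operatorname{supp}F\subset[0,R]. \tag{8.1}$$
Then $S_R^\delta$ is bounded on $L^1$ for $\delta>\frac{d-1}2$, and is of weak type $(1,1)$ for $\delta=\frac{d-1}2$.

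Only (8.1) needs checking, and by scaling we may take $R=1$. The heat semigroup is contractive on $L^1$, and it maps $L^1$ to $L^\infty$ by Nash's argument. That argument applies because the two-dimensional factors are bi-Lipschitz to a plane or half-plane, and the three-dimensional factors satisfy Sobolev's inequality by (1.2). For $p_0=\frac{2d+2}{d+3}$, the Stein–Tomas theorem and (1.2) give
$$\|F(P_X)\|_{1\to2}\le\|F(P_X)e^{\Delta_X}\|_{p_0\to2}\,\|e^{-\Delta_X}\|_{1\to p_0}\lesssim\|F\|_{L^2}.$$

Conversely, suppose $S_1^\delta$ is bounded on $L^1(X)$. Then $\delta>0$, by interpolation, (1.2) and Fefferman's ball multiplier theorem [Fe].

We now transplant as in [KST]. The space $X$ contains Euclidean balls of arbitrarily large radius. Copy fixed $f,g\in C_c^\infty(\mathbb R^d)$ to the centres of these balls. Approximate $(1-\rho^2)_+^\delta$ uniformly by even functions with compactly supported Fourier transform. By (F2), $\langle S_1^\delta f,g\rangle_X$ tends to its Euclidean value as the radius tends to infinity. Hence $S_1^\delta$ is bounded on $L^1(\mathbb R^d)$, which happens exactly when $\delta>\frac{d-1}2$.

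**(b)** Seeger [Se] proved this estimate on $\mathbb R^2$ for $1<p<4/3$. Apply (a), which also covers $p=1$.

**(c)** Write $\delta_c=\delta_c(p,2)$ and $\mathcal H=L^2((0,\infty),dt/t)$. Carbery's square function theorem [Ca] (see [Le] for this form) gives, on $\mathbb R^2$,
$$\big\|\phi\big(2^k(1-t|D|)\big)f\big\|_{L^p(\mathcal H)}\le C_\varepsilon2^{k(\delta_c-1/2+\varepsilon)}\|f\|_p .$$
Here $2\le p<\infty$, $k\ge3$, $\varepsilon>0$, and $\phi$ ranges over a bounded subset of $C_c^\infty[\frac12,2]$.

By the Marcinkiewicz–Zygmund theorem, each $W_j^*$ is bounded on $L^p(\mathcal H)$. So (1.1) transfers this estimate to $X$. It also transfers the usual Littlewood–Paley $g$-function estimates.

Decompose
$$(1-\rho^2)_+^\delta=e^{-\rho^2}+m_0(\rho)+\sum_{k\ge3}2^{-k\delta}\phi_k\big(2^k(1-\rho)\big),\qquad\rho\ge0.$$
Here the $\phi_k$ are bounded in $C_c^\infty[\frac12,2]$, and $m_0$ is an even Schwartz function vanishing at $0$. We use the elementary inequality
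$$\sup_t|F(t)|^2\le2\|F\|_{\mathcal H}\,\|tF'\|_{\mathcal H}.$$

For $F(t)=\phi_k(2^k(1-tP_X))f$, the function $2^{-k}tF'(t)$ has the same form as $F$. Hence
$$\big\|\sup_t|F|\big\|_p\lesssim2^{k(\delta_c+\varepsilon)}\|f\|_p .$$
These bounds are summable against $2^{-k\delta}$ when $\varepsilon<\delta-\delta_c$. The term $m_0$ is handled in the same way, using $g$-functions. The term $e^{-\rho^2}$ is covered by Stein's maximal theorem for symmetric contraction semigroups [St]. This proves the maximal estimate.

If $f$ is smooth and compactly supported in the regular part, then $(1+\Delta_X)(S_R^\delta f-f)\to0$ in $L^2$. The heat kernel bound shows that $(1+\Delta_X)^{-1}$ maps $L^2$ to $L^\infty$, so $S_R^\delta f\to f$ uniformly. Density and the maximal estimate give almost everywhere convergence for all $f\in L^p$.

**(d)** Apply (1.1) to $m(\rho)=e^{it\rho}(1+\rho)^{-s}$, in both directions. The $W_j$ do not depend on $t$, so we may integrate the $p$-th powers of the norms over $t\in[1,2]$. ∎

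## References

- [BFM] M. Blair, G. A. Ford, J. Marzuola, *$L^p$-bounds on spectral clusters associated to polygonal domains*, arXiv:1504.00079.
- [Ca] A. Carbery, *The boundedness of the maximal Bochner–Riesz operator on $L^4(\mathbb R^2)$*, Duke Math. J. 50 (1983).
- [CS] L. Carleson, P. Sjölin, *Oscillatory integrals and a multiplier problem for the disc*, Studia Math. 44 (1972).
- [CT] J. Cheeger, M. Taylor, *On the diffraction of waves by conical singularities I*, Comm. Pure Appl. Math. 35 (1982).
- [CLSY] P. Chen, S. Lee, A. Sikora, L. Yan, *Bounds on the maximal Bochner–Riesz means for elliptic operators*, arXiv:1803.03369.
- [COSY] P. Chen, E. M. Ouhabaz, A. Sikora, L. Yan, *Restriction estimates, sharp spectral multipliers and endpoint estimates for Bochner–Riesz means*, J. Anal. Math. 129 (2016); arXiv:1202.4052.
- [DGZ] P. D'Ancona, X. Gao, J. Zhang, *$L^p$ bounds for wave operators with critical electromagnetic potentials*, arXiv:2609.07464.
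- [DOS] X. T. Duong, E. M. Ouhabaz, A. Sikora, *Plancherel-type estimates and sharp spectral multipliers*, J. Funct. Anal. 196 (2002).
- [FSWZZ] L. Fanelli, X. Su, Y. Wang, J. Zhang, J. Zheng, *Intertwining operators beyond the Stark effect*, arXiv:2412.04406.
- [Fe] C. Fefferman, *The multiplier problem for the ball*, Ann. of Math. 94 (1971).
- [Fo] G. A. Ford, *The fundamental solution and Strichartz estimates for the Schrödinger equation on flat Euclidean cones*, Comm. Math. Phys. 299 (2010).
- [GWZ] L. Guth, H. Wang, R. Zhang, *A sharp square function estimate for the cone in $\mathbb R^3$*, Ann. of Math. 192 (2020).
- [Hö] L. Hörmander, *The Analysis of Linear Partial Differential Operators IV*, Springer, 1985.
- [JZZ] Q. Jia, J. Zhang, J. Zheng, *Bochner–Riesz means on a conical singular manifold*, arXiv:2510.26059.
- [KST] C. Kenig, R. Stanton, P. Tomas, *Divergence of eigenfunction expansions*, J. Funct. Anal. 46 (1982).
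- [Le] S. Lee, *Square function estimates for the Bochner–Riesz means*, Anal. PDE 11 (2018).
- [MSZ] C. Miao, X. Su, J. Zheng, *The $W^{s,p}$-boundedness of stationary wave operators for the Schrödinger operator with inverse-square potential*, Trans. Amer. Math. Soc. 376 (2023).
- [OAI] OpenAI, *Bochner–Riesz multipliers in three dimensions*, preprint, September 2026, github.com/openai/math.
- [SC] L. Saloff-Coste, *Uniformly elliptic operators on Riemannian manifolds*, J. Differential Geom. 36 (1992).
- [Se] A. Seeger, *Endpoint inequalities for Bochner–Riesz multipliers in the plane*, Pacific J. Math. 174 (1996).
- [St] E. M. Stein, *Topics in Harmonic Analysis Related to the Littlewood–Paley Theory*, Princeton, 1970.
- [Wa] G. N. Watson, *A Treatise on the Theory of Bessel Functions*, 2nd ed., Cambridge, 1944.
- [Wr] B. Wróbel, *On the consequences of a Mihlin–Hörmander functional calculus: maximal and square function estimates*, Math. Z. 287 (2017).
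- [Wu] S. Wu, *On the Bochner–Riesz operator in $\mathbb R^3$*, J. Anal. Math. 149 (2023).
- [XYZ] Y. Xiong, X. Yao, J. Zhang, *Intertwining operators for relativistic Hardy operators and applications*, arXiv:2611.37070.
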